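# Global convergence to the ground state for the degenerate Keller–Segel equation in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Keller–Segel equation with diffusion $\Delta\rho^m$ in $\mathbb R^n$, $n\ge3$. For $m>n/2$ we prove that every solution with finite second moment converges to the ground state with the same mass and centre of mass. The second moment stays bounded, and the energy converges at the rate $t^{-2/n}$, whose exponent is optimal. No symmetry or smallness is assumed. We also prove convergence up to translations for $m=n/2$ and for a range of Riesz kernels. The main tool is a new virial inequality from which the internal motion of each cluster of mass has been removed.

## 1. Introduction

Let $n\ge2$, $0<\lambda<n-1$ and $W(x)=-|x|^{-\lambda}/\lambda$. We study

$$\partial_t\rho=\Delta\rho^m+\operatorname{div}(\rho\,\nabla W*\rho)\qquad\text{in }\mathbb R^n \tag{1.1}$$

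in the diffusion-dominated regime $m>1+\lambda/n$. By scaling we take the mass to be one. The Newtonian case $\lambda=n-2$ is the degenerate Keller–Segel, or Smoluchowski–Poisson, equation. Equation (1.1) is the Wasserstein gradient flow of

$$E[\rho]=\frac1{m-1}\int\rho^m-I[\rho],\qquad I[\rho]=\frac1{2\lambda}\iint\frac{\rho(x)\rho(y)}{|x-y|^\lambda}\,dx\,dy .$$

Minimizers of $E$ are called ground states, and $E_*$ denotes their energy.

Ground states are known to exist in great generality. See [Li, CHMV] for $\mathbb R^n$, and Carrillo, Fetecau and Park [CFP] for general attractive potentials on hyperbolic and Euclidean space. The question behind this theory is whether the evolution actually converges to them.

When $W$ is bounded at infinity, the energy does not confine the mass. A solution might split into clusters that drift apart, or leak mass to infinity. Ruling this out is a known open problem [CHVY, CHMV, CCY, Sh1]. For the Keller–Segel equation in dimensions $n\ge3$ it was stated again as open by Lisini and Mainini in August 2026 [LM].

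### Previous results

* Kim and Yao [KY] proved convergence for the Newtonian kernel and radial, compactly supported data.
* Carrillo, Hittmeir, Volzone and Yao [CHVY] proved convergence without symmetry in dimension two, where the Newtonian kernel is logarithmic and confining. This was extended to measure data in [LM].
* For certain kernels bounded at infinity, Shu proved convergence in dimension one for even data below an energy threshold [Sh1], and tightness for radial solutions in dimension two [Sh2].
* Deng [De] proved exponential convergence in dimension one for smooth kernels that grow at infinity.

To my knowledge, convergence for general data in dimension $n\ge3$ was not known for any $m$, for the Newtonian kernel or any other kernel $-|x|^{-\lambda}$.

### New results

**Theorem A.** *Let $n\ge3$, $\lambda=n-2$ and $m>n/2$. Let $\rho_0$ be any probability measure with finite second moment, and let $\rho(t)$ be the gradient flow solution of (1.1) starting from $\rho_0$. Let $\rho_\infty$ be the ground state with the same centre of mass as $\rho_0$. Then*

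$$\sup_{t\ge0}\int|x|^2\rho(t)<\infty,\qquad 0\le E[\rho(t)]-E_*\le Ct^{-2/n}\quad(t\ge1),$$

*where $C$ may depend on $\rho_0$, and $\rho(t)\to\rho_\infty$ in $L^q(\mathbb R^n)$ for every $1\le q<\infty$. The exponent $2/n$ cannot be increased.*

In three dimensions this covers every $m>3/2$, including the standard exponents $m=5/3$ and $m=2$.

**Theorem B.** *Let $n\ge2$, $0<\lambda<n-1$ and $m>1$ satisfy*

$$\frac{\lambda}{m-1}\le n-\lambda\max\Big\{1,\frac{n-\lambda}2\Big\}, \tag{1.2}$$

*and suppose that $\lambda\ge n-2$ or $m\ge2$. Let $\bar\rho$ be the ground state centred at $0$. For every solution in the sense of Section 2 there are points $x(t)$ such that $\rho(t,\cdot+x(t))\to\bar\rho$ in $L^q$ for every $1\le q<\infty$.*

For the Newtonian kernel, (1.2) reads $m\ge n/2$. The remaining range $2-2/n<m<n/2$, which is $4/3<m<3/2$ in three dimensions, is not settled here. Nor do we treat the flow on hyperbolic space.

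### Idea of the proof

The classical virial identity is $\frac d{dt}\int|x|^2\rho=2n\int\rho^m-2\lambda I[\rho]$. Each cluster contributes terms of order one and of both signs to the right side. These hide the attraction between clusters at distance $L$, which is only of order $L^{-\lambda}$.

We therefore subtract from the second moment the internal variance of an optimally chosen family of clusters. The gradient of the resulting functional translates each cluster rigidly. We compare this gradient with a field of Steiner symmetrization type, along which the attraction has a favourable sign. The key estimate, Proposition 4.1, bounds the square of the difference of the two fields by that favourable term. The error can then be paid for with the energy dissipation, which is integrable in time.

Continuous Steiner symmetrization [Br] was brought to this equation in [CHVY], and was used to prove tightness in [Sh1, Sh2]. Lemma 3.1 is an infinitesimal variant of that idea. The cells in Section 4 are the power cells familiar from quantization and semi-discrete optimal transport.

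## 2. Solutions and quoted results

Write $\rho(A)=\int_A\rho$, $M_2=\int|x|^2\rho$ and $a=n(m-1)$, so that $a>\lambda$. On bounded subsets of $L^1\cap L^\infty$, the function $|\nabla W|*\rho$ is uniformly bounded, and $E$ and $I$ are Lipschitz for the $L^1$ norm.

A probability density $\rho$ is *admissible* if it is bounded and continuous, $M_2<\infty$, $\rho^m\in H^1$, and

$$\nabla\rho^m+\rho\,\nabla W*\rho=-\rho v\qquad\text{with}\qquad D:=\int|v|^2\rho<\infty .$$

In particular $\nabla\rho^m\in L^1$.

A *solution* is a curve of probability densities $\rho\in C([0,\infty);L^1)\cap L^\infty((0,\infty)\times\mathbb R^n)$ with $M_2(0)<\infty$, admissible for a.e. $t$, which satisfies $\partial_t\rho+\operatorname{div}(\rho v)=0$ in distributions and

$$E[\rho(t_2)]+\int_{t_1}^{t_2}D\,dt\le E[\rho(t_1)]\qquad(0\le t_1<t_2). \tag{2.1}$$

Then $M_2$ is locally absolutely continuous with $M_2'=2\int x\cdot v\,\rho$. The centre of mass is constant because $\int\rho v=0$.

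We use the following known results, together with standard rearrangement inequalities [LL].

**(K1)** Let $\lambda=n-2>0$ and $m>2-2/n$. Every probability measure with finite second moment generates a unique gradient flow. The flow is continuous in the quadratic Wasserstein distance, and after any positive time shift it is a solution in the above sense. Continuity in $x$ follows from the Hölder estimates for porous medium equations with bounded drift [HZ, Bl]. The other properties are in [LM, Theorem 1.2].

**(K2)** Ground states exist and $-\infty<E_*<0$. They are stationary, continuous, compactly supported, and radially nonincreasing about a point. Minimizing sequences are relatively compact in $L^1$ up to translations [Li, CHMV].

**(K3)** Suppose $\lambda\ge n-2$ or $m\ge2$. Every bounded probability density with $\rho^m\in H^1$ and $\nabla\rho^m+\rho\nabla W*\rho=0$ is a translate of a single ground state $\bar\rho$. Radial symmetry is proved in [CHVY, CHMV], and uniqueness in [LY, CCH, CGHMV, DYY].

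## 3. Chords

In Sections 3 and 4, constants depend only on $n$ and $\lambda$. Fix an admissible $\rho$ and a height $h>0$.

Choose $X=(x,s)$ and $X'=(x',s')$ uniformly in the subgraph $\{0<s<\rho(x)\}$, and choose $e$ uniformly in $S^{n-1}$, all independently. Thus $x$ and $x'$ have law $\rho$. We write $\mathbb P,\mathbb E$ for the joint probability and expectation, and $\mathbb P_e,\mathbb E_e$ when only $e$ is random.

Define the *chord* $\Gamma=\Gamma(X,e)$ as follows.

* If $\rho(x)>h$, it is the component containing $x$ of $(x+\mathbb Re)\cap\{\rho>\max(s,h)\}$.
* If $\rho(x)\le h$, it is $\{x\}$.

Almost surely $\Gamma$ is bounded. Let $\ell$ be its length, and let $\xi$ be the scalar product of its midpoint with $e$. Primes denote the same objects for $X'$. By Fubini's theorem,

$$\text{given $e$ and $\Gamma$, the point $x$ is uniformly distributed on $\Gamma$.} \tag{3.1}$$

Set

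$$d=|x-x'|+\ell+\ell',\qquad G_h=\mathbb E\big[(\xi-\xi')^2d^{-\lambda-2}\big],\qquad \Pi_h=\int\min(\rho,h)^m\le h^{m-1}.$$

Note that $|\xi-\xi'|\le d$.

**Lemma 3.1.** *Let $g(\tau)=\tau$, or let $g(\tau)=\max(-R,\min(\tau,R))$ for some $R>0$. Then*

$$\mathbb E[g(\xi)\,v(x)\cdot e]\le\Pi_h-\tfrac12\,\mathbb E\big[(g(\xi)-g(\xi'))(\xi-\xi')\,d^{-\lambda-2}\big].$$

*Proof.* By (3.1), $\mathbb E\xi^2\le M_2$. So it suffices to treat the truncations and then let $R\to\infty$. Fix $e$, and write $v\cdot e=-\partial_e\rho^m/\rho-\partial_eW*\rho$.

*Diffusion.* On almost every nondegenerate chord, $\rho$ is absolutely continuous, is at least $h$, and has equal values at the two ends. Hence $\partial_e\rho^m/\rho=\frac m{m-1}\partial_e\rho^{m-1}$ has integral zero along the chord, while $g(\xi)$ is constant there. So only $\{\rho\le h\}$ contributes, and its contribution is

$$-\int g(x\cdot e)\,\partial_e\min(\rho,h)^m=\int g'(x\cdot e)\min(\rho,h)^m\le\Pi_h .$$

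*Attraction.* By antisymmetry this term equals $-\frac12\mathbb E[(g(\xi)-g(\xi'))\,\partial_eW(x-x')]$. Condition on both chords, and suppose that $q=\xi-\xi'\ge0$.

The variable $(x-x')\cdot e-q$ is a difference of independent centred uniform variables. Its law is therefore a mixture of uniform laws on intervals $[-k,k]$, where $k=0$ is allowed.

Let $\beta$ be the distance between the two lines, which is almost surely positive. Then $W(x-x')=F(((x-x')\cdot e)^2)$ with $F(\tau)=-(\tau+\beta^2)^{-\lambda/2}/\lambda$. Any two points of the two chords are within distance $d$, so $F'\ge\frac12d^{-\lambda-2}$ on the relevant range. The mean of $\partial_eW$ over $[q-k,q+k]$ is thus

$$\frac{F((q+k)^2)-F((q-k)^2)}{2k}\ge q\,d^{-\lambda-2}.$$

The case $q\le0$ is symmetric. Since $g$ is nondecreasing, the lemma follows. ∎

Next we show that long chords are rare. If $\ell>2r$, then one of the two segments of length $r$ from $x$ in the directions $\pm e$ lies in $\{\rho>h\}$. Polar coordinates give

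$$\mathbb P_e(\ell>2r)\le Cr^{-n}\,\big|\{\rho>h\}\cap(B_r(x)\setminus B_{r/2}(x))\big|. \tag{3.2}$$

Using $\mathbf 1_{\{\rho>h\}}\le\rho/h$ and summing over the radii $2^kr$, we get

$$\mathbb E_e[\ell^2;\ \ell>2r]\le\frac Ch\int_{|y-x|\ge r/2}|x-y|^{2-n}\rho(y)\,dy. \tag{3.3}$$

Choose $\eta_0\in(0,1)$ with $\mathbb P_e(|e_1|\ge2\eta_0)\ge3/4$. Call the pair $(x,x')$ *$h$-separated* if

$$\big|\{\rho>h\}\cap B_{2|x-x'|}(x)\big|\le\varepsilon_0|x-x'|^n .$$

By (3.2) we can fix $\varepsilon_0=\varepsilon_0(n)$ so that, for such a pair, each of $\ell,\ell'$ exceeds $\eta_0|x-x'|$ with probability at most $1/4$. Then, with probability at least $1/4$ in $e$,

$$|\xi-\xi'|\ge\eta_0|x-x'|\qquad\text{and}\qquad \ell,\ell'\le|x-x'|. \tag{3.4}$$

Let $\Sigma_h$ be the set of $h$-separated pairs. From (3.4),

$$\iint_{\Sigma_h}\frac{\rho(x)\rho(y)}{|x-y|^\lambda}\le CG_h. \tag{3.5}$$

For every ball $B$ of radius $R$ we also have

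$$\iint_{\Sigma_h\cap(B\times B)}\frac{\rho(x)\rho(y)}{|x-y|^\lambda}\le C\big(R\sqrt D+\Pi_h\big). \tag{3.6}$$

To see this, centre $B$ at $0$ and apply Lemma 3.1 with truncation at $2R$. For $x,x'\in B$, (3.4) implies $g(\xi)=\xi$ and $g(\xi')=\xi'$.

## 4. A virial inequality for clusters

Put

$$\delta=\frac1{10(n+2)},\qquad \kappa=2^{-n-1}\delta^n\varepsilon_0\,h .$$

For a finite, possibly empty, family of balls $B_{R_i}(z_i)$, let

$$q_i(x)=R_i^2-|x-z_i|^2,\qquad u=\max(0,\max_iq_i).$$

For $r\ge0$ define

$$\Psi_{h,r}[\rho]=\sup\Big\{\int u\rho-\kappa\sum_iR_i^{n+2}\ :\ \text{all }R_i\ge r\Big\}. \tag{4.1}$$

Let $u_j$ be the function $u$ of the family without its $j$th ball. Put

$$\gamma_j=q_j-u_j,\qquad C_j=\{\gamma_j>0\},\qquad \mu_j=\rho(C_j).$$

The *cells* $C_j\subset B_{R_j}(z_j)$ are disjoint. Each $\gamma_j$ is concave, since $|x|^2+q_j$ is affine and $|x|^2+u_j$ is convex.

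Deleting the $j$th ball lowers $\int u\rho$ by $\int_{C_j}\gamma_j\rho\le R_j^2\mu_j$. So in (4.1) we may restrict to families with $\mu_j\ge\kappa R_j^n$ for all $j$. Their radii are at most $\kappa^{-1/n}$, whence

$$0\le\Psi_{h,r}\le Ch^{-2/n}. \tag{4.2}$$

If $r>0$, such families have a bounded number of balls. Their centres lie in a bounded set, because each ball carries mass at least $\kappa r^n$. The supremum is therefore attained.

The balls of an optimal family are distinct, so the cells and $\{u=0\}$ cover almost all of $\mathbb R^n$. Define

$$b(x)=x+\tfrac12\nabla u(x).$$

Thus $b=z_j$ on $C_j$, and $b(x)=x$ a.e. outside the cells.

**Proposition 4.1.** *For $r>0$ and any optimal family,*

$$\mathbb E\big[(\xi-b(x)\cdot e)^2\big]\le\frac ChH+Cr^2,\qquad\text{where } H=\mathbb E\big[(\xi-\xi')^2(d+r)^{-n}\big].$$

*Proof.* **Step 1: optimality conditions.** With the cells held fixed, $(z_j,R_j)$ maximizes $\int_{C_j}q_j\rho-\kappa R_j^{n+2}$ subject to $R_j\ge r$. Varying $z_j$ shows that $z_j$ is the barycentre of $\rho$ on $C_j$. Increasing $R_j$ gives $\mu_j\le\frac{n+2}2\kappa R_j^n$. Deleting the ball gives $\int_{C_j}\gamma_j\rho\ge\kappa R_j^{n+2}$. With Jensen's inequality we obtain

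$$\mu_j\ge\kappa R_j^n,\qquad \gamma_j(z_j)\ge\frac{2R_j^2}{n+2}=20\delta R_j^2. \tag{4.3}$$

**Step 2: a local scale.** Let $R(x)$ be the largest of $r$ and of those $R_j$ for which $|x-z_j|\le2R_j$.

If $\tau\ge R(x)$, every ball of the family that meets $B_\tau(x)$ has radius at most $\tau$. Indeed, a ball with $R_j>\tau$ meeting $B_\tau(x)$ would have $|x-z_j|\le2R_j$, contradicting $\tau\ge R(x)$. Hence $u\le\tau^2$ on $B_\tau(x)$.

Adding the ball $B_{2\tau}(x)$ would raise $u$ by at least $2\tau^2$ on $B_\tau(x)$. Optimality therefore gives

$$\rho(B_\tau(x))\le2^{n+1}\kappa\tau^n\qquad(\tau\ge R(x)).$$

Take $\tau=|x-y|/\delta$. By the choice of $\kappa$, the pair $(x,y)$ is $h$-separated whenever $|x-y|\ge\delta R(x)$. Since $R(x)\ge r$, (3.4) yields

$$\int\omega\rho\le CH,\qquad\text{where }\ \omega(x)=\int_{|y-x|\ge\delta R(x)}|x-y|^{2-n}\rho(y)\,dy. \tag{4.4}$$

**Step 3: good and bad chords.** If $R(x)>r$, choose an index $j$ with $R(x)=R_j$ and $|x-z_j|\le2R_j$. Call $x$ *central* if $R(x)>r$ and $|x-z_j|\le2\delta R_j$.

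Suppose $R(x)>r$ and $x$ is not central. Since $z_j$ is the barycentre, $\int_{C_j}|x-y|\rho(y)\,dy\ge2\delta R_j\mu_j$. Also $|x-y|\le3R_j$ on $C_j$. So $C_j$ has mass at least $\delta\mu_j/3$ at distance at least $\delta R_j$ from $x$. By (4.3), $hR_j^2\le C\omega(x)$. Thus every noncentral point satisfies

$$R(x)^2\le r^2+C\omega(x)/h. \tag{4.5}$$

Suppose instead that $x$ is central. By Step 2, $u_j$ is $2R_j$-Lipschitz on $B_{R_j}(x)$. For $|y-z_j|\le6\delta R_j$, (4.3) then gives

$$\gamma_j(y)\ge(20\delta-36\delta^2-12\delta)R_j^2>0 .$$

So the closed ball of radius $4\delta R(x)$ about $x$ lies in $C_j$.

Call $(X,e)$ *good* if $x$ is central and $\ell\le4\delta R(x)$, and *bad* otherwise. A good chord lies in a single cell. By (4.5), by (3.3) with radius $2\delta R(x)$, and by (4.4),

$$\mathbb E\big[(R(x)+\ell)^2;\ \text{bad}\big]\le Cr^2+CH/h. \tag{4.6}$$

Since $|\xi-b(x)\cdot e|\le R(x)+\ell$, this bounds the contribution of the bad chords.

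**Step 4: variance within a cell.** Fix $e$. Let $\hat C_j$ be the part of the subgraph above $C_j$, and let $A_j=\{X:\Gamma(X,e)\subset C_j\}$. All points of $\hat C_j\setminus A_j$ are bad.

Put $\zeta=\xi$ on $A_j$, and $\zeta=x\cdot e$ on $\hat C_j\setminus A_j$. By (3.1), the mean of $\zeta$ on $\hat C_j$ is exactly $z_j\cdot e$. Hence

$$\int_{\hat C_j}(\zeta-z_j\cdot e)^2=\frac1{2\mu_j}\iint_{\hat C_j\times\hat C_j}(\zeta-\zeta')^2\le\frac1{2\mu_j}\iint_{A_j\times A_j}(\xi-\xi')^2+4R_j^2\,|\hat C_j\setminus A_j| .$$

On $A_j\times A_j$ we have $d+r\le7R_j$, so $1/\mu_j\le Ch^{-1}(d+r)^{-n}$ by (4.3). On $C_j$ we have $R_j\le R(x)$. Sum over $j$, average over $e$, and use (4.6). Since $\zeta=\xi$ on good chords, this bounds their contribution as required. ∎

**Proposition 4.2.** *Along any solution, and for $h,r>0$, the function $\Phi=M_2+\Psi_{h,r}$ is locally absolutely continuous. For a.e. $t$,*

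$$\frac{\Phi'}{2n}\le\Pi_h-\frac12G_h+C\sqrt{D\,(H/h+r^2)}. \tag{4.7}$$

*Proof.* The functions $u$ that compete in (4.1) can be taken $2\kappa^{-1/n}$-Lipschitz. Hence

$$|\Psi_{h,r}(t_2)-\Psi_{h,r}(t_1)|\le2\kappa^{-1/n}\int_{t_1}^{t_2}\sqrt D\,dt.$$

Let $t$ be a point of differentiability of $\Psi_{h,r}$ and a Lebesgue point of $t\mapsto\rho v\in L^2(\mathbb R^n)$. Fix a family that is optimal at time $t$. Then $\tau\mapsto\Psi_{h,r}(\tau)-\int u\rho(\tau)$ has a minimum at $\tau=t$, so $\Psi_{h,r}'(t)=\int\nabla u\cdot v\,\rho$. Consequently

$$\Phi'=2\int b\cdot v\,\rho=2n\,\mathbb E[(b\cdot e)(v\cdot e)].$$

Write $b\cdot e=\xi+(b\cdot e-\xi)$. Apply Lemma 3.1 to the first term. Apply the Cauchy–Schwarz inequality and Proposition 4.1 to the second. ∎

## 5. Proof of Theorem B

**Step 1: the solution spreads slowly.** For $T\ge1$ and $0<\varepsilon\le1$, set

$$L=T^{1/(\lambda+2)},\qquad h=\varepsilon L^{-\lambda/(m-1)},\qquad r=L^{1-\lambda/2}.$$

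If $\lambda\ge n-2$, splitting at $d=L$ gives $H\le L^{\lambda+2-n}(G_h+L^{-\lambda})$. If $\lambda<n-2$, then $H\le r^{\lambda+2-n}G_h$. In both cases (1.2) gives

$$H/h+r^2\le2\varepsilon^{-1}L^2(G_h+L^{-\lambda}).$$

By (4.7) and Young's inequality,

$$\frac{\Phi'}{2n}+\frac14G_h\le2\varepsilon^{m-1}L^{-\lambda}+C_\varepsilon L^2D .$$

Integrate from $T$ to $t\le2T$, and let $T\to\infty$ with $\varepsilon$ fixed. By (2.1), $\int_T^\infty D\to0$. By (4.2), $\Psi_{h,r}\le C_\varepsilon L^{2\lambda/a}=o(L^2)$. Since $TL^{-\lambda}=L^2$, we obtain

$$M_2(t)+\frac n2\int_T^tG_h\le M_2(T)+4n\varepsilon^{m-1}L^2+o(L^2). \tag{5.1}$$

As $\varepsilon$ is arbitrary, summation over dyadic intervals gives $M_2(t)=o(t^{2/(\lambda+2)})$.

Now take $\varepsilon=1$ in (5.1). For each large $T$ there is an admissible time $t_T\in[T,2T]$ at which

$$M_2=o(L^2),\qquad G_h\le CL^{-\lambda},\qquad D=o(L^{-\lambda-2}). \tag{5.2}$$

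**Step 2: tightness at these times.** Let $R=(\varepsilon_0h)^{-1/n}=CL^{\lambda/a}$. Since $|\{\rho>h\}|\le1/h$, all pairs at distance at least $R$ are $h$-separated. For any fixed $\theta>0$, (3.5) and (5.2) give

$$\mathbb P(|x-x'|\ge R)\le C(\theta L)^\lambda G_h+\frac{2M_2}{(\theta L)^2}\le C\theta^\lambda+o(1).$$

So this probability tends to zero, and some ball $B$ of radius $R$ carries mass $1-o(1)$.

For $S>0$, apply (3.6) at the new height $(\varepsilon_0S^n)^{-1}$. At this height all pairs at distance at least $S$ are separated, so

$$\mathbb P\big(x,x'\in B,\ S\le|x-x'|<2S\big)\le CS^\lambda\big(R\sqrt D+S^{-a}\big).$$

Summing over the dyadic multiples of $S$ up to $2R$ gives

$$\mathbb P(|x-x'|\ge S)\le o(1)+CR^{1+\lambda}\sqrt D+CS^{\lambda-a}.$$

Since $\lambda<n-1$, we have $(n-\lambda)(1+\lambda)\ge n$. With (1.2) this yields

$$\frac\lambda a\le1-\frac{\lambda(n-\lambda)}{2n}\le\frac{\lambda+2}{2(1+\lambda)} .$$

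Hence $R^{1+\lambda}\sqrt D\to0$ by (5.2). Therefore $\limsup_{T\to\infty}\mathbb P(|x-x'|\ge S)\le CS^{\lambda-a}$ for every $S$. As $a>\lambda$, suitable translates of $\rho(t_T)$ are tight along any sequence $T\to\infty$.

**Step 3: the limit.** These translates are bounded in $L^\infty$, and their $m$th powers are bounded in $H^1$. So a subsequence converges in $L^1$ to a bounded probability density. Since $D\to0$, the limit is stationary, and by (K3) it is a ground state.

The energy is nonincreasing, so $E[\rho(t)]\to E_*$ as $t\to\infty$. By (K2) and (K3), $\rho(t)$ converges to $\bar\rho$ in $L^1$ up to translations. The $L^\infty$ bound gives the other exponents $q$. ∎

## 6. Controlling the energy by the dissipation

From now on $n\ge3$ and $\lambda=n-2$. Put $\sigma=|S^{n-1}|$, so that $\Delta W=\sigma\delta_0$. To remove the translations and obtain a rate, we need the following inequality of Łojasiewicz type.

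**Proposition 6.1.** *Let $\rho$ be admissible and let $\mu=\rho(B_S^c)\le1/2$. Then*

$$E[\rho]-E_*\le C(\mu+\sqrt D),$$

*where $C$ depends only on $n,m,S$ and an upper bound for $\|\rho\|_\infty$.*

*Proof.* Put $\eta=\mu+\sqrt D$. A star denotes symmetric decreasing rearrangement.

**Step 1: $I[\rho^*]-I[\rho]\le C\eta$.** Let $f=\rho\mathbf 1_{B_{2S}}$. Since $\|f^*-\rho^*\|_1\le\|f-\rho\|_1\le\mu$, it suffices to prove the claim for $f$. In this step, centre $f^*$ at the barycentre $z$ of $f$.

The potential $U=-W*f^*$ is radial about $z$, and $|\nabla U|\le C|x-z|$ by Newton's theorem. So $U+C|x-z|^2$ is radially nondecreasing, and its integral against $f^*-f$ is nonpositive. As $I$ is convex,

$$I[f^*]-I[f]\le\int U(f^*-f)\le C\int|x-z|^2(f-f^*). \tag{6.1}$$

Consider the chords of the sets $\{f>s\}$, with no lower height cutoff. Denote their lengths by $\ell_f$ and their midpoint coordinates by $\xi_f$. Write $\langle\cdot\rangle$ for the integral over the subgraph of $f$, averaged over $e$. Then

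$$\frac1n\int|x-z|^2f=\big\langle(\xi_f-z\cdot e)^2\big\rangle+\frac1{12}\langle\ell_f^2\rangle .$$

Let $\ell_+$ be the distance from $x$ to the forward end of its chord. Polar coordinates give

$$\frac13\langle\ell_f^2\rangle=\langle\ell_+^2\rangle\le\frac2\sigma\int_0^\infty\iint_{\{f>s\}\times\{f>s\}}|x-y|^{2-n}\,dx\,dy\,ds,$$

with equality for $f^*$. By Riesz's rearrangement inequality, $\langle\ell_f^2\rangle$ is at most the corresponding quantity for $f^*$. For $f^*$, every midpoint coordinate equals $z\cdot e$. Hence

$$\frac1n\int|x-z|^2(f-f^*)\le\big\langle(\xi_f-z\cdot e)^2\big\rangle=\frac1{2\|f\|_1}\,\mathbb E_e\iint(\xi_f-\xi_f')^2\,dX\,dX'. \tag{6.2}$$

The chord of $f$ coincides with the chord $\Gamma$ of Section 3 unless $x\notin B_S$, or $s\le h$, or $\Gamma\not\subset B_{2S}$. The first two cases have measure at most $\mu+Ch$.

Suppose $x\in B_S$, $s>h$ and $\Gamma\not\subset B_{2S}$. Then $\Gamma$ contains a segment of length $S/2$ in $\{\rho>s\}\setminus B_S$, at distance at least $S/2$ from $x$. This has probability at most $C|\{\rho>s\}\setminus B_S|$ in $e$. Integrating over $x\in B_S$ and $s>0$ gives at most $C\mu$.

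When neither $X$ nor $X'$ is exceptional, $|\xi|,|\xi'|\le2S$ and $d\le12S$. Lemma 3.1, with truncation at $2S$, therefore bounds (6.2) by $C(\mu+h+h^{m-1}+\sqrt D)$. Let $h\to0$ and use (6.1).

**Step 2: $\rho^*$ is almost stationary.** Centre $\rho^*$ at $0$ and write $r=|x|$. Put

$$P=(\rho^*)^m\in H^1,\qquad N(r)=\rho^*(B_r),\qquad F=-P'-\rho^*Nr^{1-n}.$$

We claim that

$$\int_{B_{2S}}r|F|\,dx\le C\eta. \tag{6.3}$$

We first bound $F_+$ by Talenti's level set method [Ta]. Let $p=\frac m{m-1}\rho^{m-1}$ and $\alpha(s)=\int_{\{\rho=s\}}|\nabla p|$. Define $\alpha^*(s)$ in the same way from $\rho^*$.

Test $v=-\nabla p-\nabla W*\rho$ with the gradients of the truncations $\min((\rho-s_1)_+,s_2-s_1)$, where $0<s_1<s_2$. The coarea formula gives, for a.e. $s>0$,

$$\alpha(s)-\sigma\rho(\{\rho>s\})=-\int_{\{\rho=s\}}v\cdot\frac{\nabla\rho}{|\nabla\rho|}.$$

The Pólya–Szegő inequality for the same truncations gives $\alpha^*\le\alpha$ a.e. For $k\ge0$, the function $\alpha\mapsto(\alpha-k)_+^2/\alpha$ is nondecreasing. By Cauchy–Schwarz, for a.e. $s\in(0,\|\rho\|_\infty)$,

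$$\frac{\big(\alpha^*(s)-\sigma\rho^*(\{\rho^*>s\})\big)_+^2}{\alpha^*(s)}\le\int_{\{\rho=s\}}\frac{|v|^2}{|\nabla p|}.$$

Multiply by $ms^{m-1}$ and integrate in $s$. The right side gives at most $D$. The left side gives $\int_{\{P'\ne0\}}F_+^2/\rho^*\,dx$. Since $F\le0$ where $P'=0$, we conclude that $\int F_+\,dx\le\sqrt D$.

Now let $0\le\chi\le1$ be a smooth radial cutoff, equal to $1$ on $B_{2S}$ and supported in $B_{3S}$. Integration by parts and symmetrization give

$$\int\chi\,x\cdot v\,\rho=n\int\rho^m-\lambda I[\rho]+O(\mu),\qquad \int\chi\,rF\,dx=n\int\rho^m-\lambda I[\rho^*]+O(\mu).$$

Here we used $\rho^*(B_S^c)\le\mu$. By Step 1, $\int\chi rF\ge-C\eta$. Since $|F|=2F_+-F$, (6.3) follows.

**Step 3: comparison with the ground state.** We use the radial transport argument of [CCH], keeping the error term.

Let $R$ be the smaller of $2S$ and the radius of the support of $\rho^*$. Then $N(R)\ge1-\mu$ and $P(R)\le C\mu$. Let $x\mapsto q(r)x$ be the increasing radial map that transports $\rho^*\mathbf 1_{B_R}$ to $N(R)\bar\rho$. It is $C^1$ for $0<r<R$, with Jacobian $J=q^{n-1}(q+rq')>0$.

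Since $N(r)\ge N(R)(r/R)^n$ and $\bar\rho$ is bounded, $q\ge1/C$. So $w=r(1-q^{-\lambda})/\lambda$ satisfies $|w|\le Cr$. Moreover,

$$\operatorname{div}\Big(w\frac xr\Big)=\frac n\lambda-\Big(1+\frac n\lambda\Big)q^{-\lambda}+Jq^{-\lambda-n}\ \ge\ \frac n\lambda\big(1-J^{-\lambda/n}\big)\ \ge\ \frac{1-J^{1-m}}{m-1}.$$

The first inequality comes from minimizing over $q$, the minimum being at $q^n=J$. The second holds because $(1-J^{-k})/k$ is nonincreasing in $k>0$.

By a change of variables and Newton's theorem,

$$\begin{aligned}
E[N(R)\bar\rho]-E[\rho^*\mathbf 1_{B_R}]&=\int_{B_R}\Big(P\,\frac{J^{1-m}-1}{m-1}+\rho^*Nr^{1-n}w\Big)dx\\
&\ge\int_{B_R}\Big(-P\operatorname{div}\Big(w\frac xr\Big)+\rho^*Nr^{1-n}w\Big)dx\\
&=-\int_{B_R}Fw\,dx-\sigma R^{n-1}P(R)w(R)\ \ge\ -C\eta .
\end{aligned}$$

The integration by parts is done on annuli exhausting $B_R$. The limit is justified because the divergence is bounded below.

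It follows that $E[\rho^*]\le E_*+C\eta$. Finally $E[\rho]=E[\rho^*]+I[\rho^*]-I[\rho]$, and Step 1 completes the proof. ∎

## 7. Proof of Theorem A

By (K1) we may shift time and assume that $\rho$ is a solution in the sense of Section 2. Constants may now depend on the solution. Put $\mathcal E(t)=E[\rho(t)]-E_*$. By Theorem B, $\mathcal E(t)\to0$ and $\rho(t,\cdot+x(t))\to\bar\rho$.

In Steps 1–3, time is large and balls are centred at $x(t)$.

**Step 1: distant mass costs energy.** We claim that there is $S_0$ such that

$$\rho(B_{S_0}^c)\le C\mathcal E. \tag{7.1}$$

If $f\ge0$ has mass $0<M\le1$, then $f(M^{1/n}\,\cdot)$ has mass one and energy at most $E[f]/M$. So $E[f]\ge ME_*$.

After translation, $U=-W*\rho$ converges uniformly to $-W*\bar\rho$. We can therefore fix $S_0$ with $U\le|E_*|/2$ outside $B_{S_0}$. With $\mu=\rho(B_{S_0}^c)$,

$$E[\rho]\ge E[\rho\mathbf 1_{B_{S_0}}]-\int_{B_{S_0}^c}U\rho\ge E_*+\tfrac12|E_*|\mu .$$

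This proves (7.1). It follows that, for every $h>0$,

$$|\{\rho>h\}|\le C(1+\mathcal E/h),\qquad \Pi_h\le C(h^m+h^{m-1}\mathcal E). \tag{7.2}$$

**Step 2: a bound for the energy.** At large admissible times, and for all $h,L>0$,

$$\mathcal E\le C\Big(\frac{M_2}{L^2}+L^{n-2}G_h+(1+\mathcal E/h)^{1-1/n}\sqrt D\Big). \tag{7.3}$$

To prove this we may assume $\mathcal E>0$. By (7.2), there is $K\ge2S_0$ such that all pairs in $B_{S_0}\times B_S^c$ are $h$-separated whenever $S\ge K(1+\mathcal E/h)^{1/n}$.

Put $R=2K(1+\mathcal E/h)^{1/n}$. Since $\rho(B_{S_0})\ge1/2$, (3.5) and Chebyshev's inequality give

$$\rho(B_R^c)\le C\big(L^{n-2}G_h+M_2/L^2\big).$$

For $2K\le S\le R$, use the height $h'=\mathcal E\,(2K/S)^n$. All pairs in $B_{S_0}\times B_S^c$ are $h'$-separated, and $\Pi_{h'}\le C\mathcal E^mS^{-a}$ by (7.2). So (3.6) gives

$$\rho\big(B_R\cap(B_{2S}\setminus B_S)\big)\le CS^{n-2}\big(R\sqrt D+\mathcal E^mS^{-a}\big).$$

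Summing dyadically, and using $a>n-2$,

$$\rho(B_R\setminus B_{2K})\le C\big(R^{n-1}\sqrt D+\mathcal E^m\big).$$

Apply Proposition 6.1 with the fixed radius $2K$. The term $C\mathcal E^m$ is absorbed into the left side because $\mathcal E\to0$. This proves (7.3).

**Step 3: the corrected second moment.** For the Newtonian kernel, $H\le G_h$. So (4.7) gives

$$\frac{\Phi'}{2n}\le\Pi_h-\frac14G_h+\frac{CD}h+Cr\sqrt D. \tag{7.4}$$

As $r\downarrow0$, $\Psi_{h,r}$ increases to $\Psi_{h,0}$.

In (4.1), write $\int u\rho$ as the supremum of $\sum_i\int_{A_i}q_i\rho$ over disjoint sets $A_i$, and optimize first over $z_i$ and $R_i$. This gives $\Psi_{h,0}=c_nh^{-2/n}-V_h$, where $c_n>0$ and

$$V_h=\inf_{(A_i)}\Big\{\sum_i\min_z\int_{A_i}|x-z|^2\rho+c_nh^{-2/n}\Big(1-\sum_i\rho(A_i)^{1+2/n}\Big)\Big\}.$$

The infimum is over finite families of disjoint Borel sets.

Put $Y_h=M_2-V_h$. The formula shows that $Y_h$ is nondecreasing in $h$. Testing with the single set $\mathbb R^n$ gives $Y_h\ge0$. Testing with $B_{S_0}$ and using (7.1) gives

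$$M_2\le Y_h+C(1+\mathcal E/h)\qquad(h\le1). \tag{7.5}$$

Integrate (7.4), let $r\to0$, and use (2.1) and (7.2). For $T$ large and $t\in[T,2T]$,

$$Y_h(t)+\frac n2\int_T^tG_h\le Y_h(T)+\frac{C\mathcal E(T)}h+CT\big(h^m+h^{m-1}\mathcal E(T)\big). \tag{7.6}$$

**Step 4: iteration.** Since $m>n/2$, we can fix $\beta$ with $1/m<\beta<2/n$. For $k\ge k_0$, with $k_0$ large, let

$$T_k=2^k,\qquad h_k=T_k^{-\beta},\qquad \mathcal E_k=\mathcal E(T_k),\qquad y_k=1+\max_{k_0\le j\le k}Y_{h_j}(T_j).$$

By (7.6) and the inequality $Y_{h_{k+1}}\le Y_{h_k}$,

$$y_{k+1}\le y_k+CT_k^\beta\mathcal E_k+CT_k^{1-\beta m}. \tag{7.7}$$

By (7.5) and (7.6),

$$\sup_{[T_k,2T_k]}M_2+\int_{T_k}^{2T_k}G_{h_k}\le C(y_k+T_k^\beta\mathcal E_k). \tag{7.8}$$

Choose an admissible time in $[T_k,2T_k]$ at which both $G_{h_k}$ and $D$ are at most three times their averages. Apply (7.3) at this time with $h=h_k$ and $L=T_k^{1/n}$. Since $\mathcal E$ is nonincreasing,

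$$\mathcal E_{k+1}\le CT_k^{-2/n}(y_k+T_k^\beta\mathcal E_k)+C\sqrt{\mathcal E_k/T_k}+CT_k^{\beta(1-1/n)-1/2}\mathcal E_k^{3/2-1/n}.$$

We have $\sqrt{\mathcal E_k/T_k}\le T_k^{-2/n}+T_k^{2/n-1}\mathcal E_k$. Also $\beta(1-1/n)<2(n-1)/n^2<1/2$ and $3/2-1/n>1$. Therefore

$$\mathcal E_{k+1}\le CT_k^{-2/n}y_k+o(1)\,\mathcal E_k .$$

So $w_k=T_k^{2/n}\mathcal E_k$ satisfies $w_{k+1}\le Cy_k+\frac12w_k$ for large $k$. As $y_k\ge1$ is nondecreasing, $w_k\le Cy_k$. Inserting this in (7.7),

$$y_{k+1}\le y_k\big(1+CT_k^{\beta-2/n}+CT_k^{1-\beta m}\big).$$

Both exponents are negative, so $y_k$ and $w_k$ are bounded. Hence $\mathcal E(t)\le Ct^{-2/n}$, and (7.8) gives $\sup_tM_2<\infty$.

**Step 5: the centre.** The bound on $M_2$ keeps $x(t)$ bounded. It also makes the first moments of $\rho(t,\cdot+x(t))$ uniformly integrable, so they converge to those of $\bar\rho$, which vanish. Since the centre of mass is conserved, $x(t)\to\int x\,d\rho_0$. Thus $\rho(t)\to\rho_\infty$ in every $L^q$, $1\le q<\infty$.

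**Step 6: optimality of the exponent.** Let $\rho_0$ be radial and bounded. By uniqueness the solution is radial, so $|\nabla W*\rho|\le|x|^{1-n}$. Fix $T>0$, and for $0\le t\le T$ set

$$R(t)=(2nT-nt)^{1/n},\qquad \varphi(t,x)=\big(1-(R(t)/|x|)^{n-2}\big)_+ .$$

The function $\varphi$ is subharmonic in $x$ and satisfies $\partial_t\varphi\ge|x|^{1-n}|\nabla\varphi|$. Hence $\int\varphi\rho$ is nondecreasing in $t$. Together with (7.1) and $x(t)\to0$, this gives, for large $T$,

$$C\mathcal E(T)\ge\int_{|x|>R(T)}\rho(T)\ge\frac12\int_{|x|>2R(0)}\rho_0 .$$

Choose $\rho_0$ whose mass outside $B_r$ is comparable to $(r\log r)^{-2}$ for large $r$. Its second moment is finite, and $\mathcal E(T)\ge cT^{-2/n}(\log T)^{-2}$ with $c>0$. ∎
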